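# Trapped Surfaces and the Event Horizon: A Proof of Eardley's Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eardley conjectured that, when all slicings of spacetime are allowed, the outer boundary of the region containing marginally outer trapped surfaces is the event horizon. We prove this for black holes that settle down to a non-extremal equilibrium state, such as a subextremal Kerr black hole. No symmetry, smallness, decay rate or regularity of the event horizon is assumed. We show that every interior point of the black hole lies on a smooth, embedded, acausal outer trapped surface. Under the null energy condition, exactly marginal surfaces of the same kind pass arbitrarily close to every point of the event horizon. The first statement was previously known in the spherically symmetric Vaidya spacetimes. The second rests on a new construction that pulls one point of a marginal surface a finite distance along a light ray while keeping the expansion zero.

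## I. Introduction

For over half a century, general relativity has had two descriptions of a black hole. One is global and uses the event horizon. The other is quasi-local and uses closed surfaces from which outgoing light fails to expand [1, 2]. In their centennial survey, Ashtekar, Berger, Isenberg and MacCallum [3] list among the open problems a definition of black holes that applies to dynamical spacetimes and does not need asymptotic flatness. The event horizon depends on the entire future. Horizons foliated by marginally outer trapped surfaces (MOTS) depend on a choice of slicing [4, 5]. One can remove this choice by taking all such surfaces at once. Our goal is to determine the boundary that results.

**Early developments**

In 1997 Eardley [6] conjectured that this boundary is the event horizon itself. He pictured a MOTS lying mostly in the far future, with a thin tendril reaching back along a horizon generator. He announced a proof under assumptions on the approach to a non-extremal final state, but to our knowledge it never appeared.

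Schnetter and Krishnan [7] then found numerically that marginal surfaces can enter the flat region of a Vaidya spacetime. Ben-Dov [8] proved that in Vaidya spacetimes of bounded mass, every point inside the event horizon lies on a *strictly* outer trapped surface. His construction uses the explicit metric and does not produce marginal surfaces. He also showed that the statement fails if the ingoing expansion must be negative as well, a phenomenon studied further by Bengtsson and Senovilla [9]. A recent review of quasi-local horizons is [10].

**Current status**

The late stage of the evolution is now much better understood. Nonlinear stability of the Kerr family was established for small angular momentum [11] and, in recent preprints, in the full subextremal range [12, 13]. Chen and Klainerman [14] and Hintz [15] proved regularity and uniqueness of the late event horizon in spacetimes approaching Kerr. An and He [16] constructed a late-time tube of MOTS converging to it. These results concern the region where the metric is nearly stationary. Eardley's conjecture concerns the whole horizon, including its birth and any mergers, and we know of no published proof without symmetry.

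We give such a proof in four Parts. Part I states the theorem. Part II treats strictly outer trapped surfaces. Part III constructs Eardley's tendrils as exact solutions of $\theta=0$. Part IV brings them to the event horizon and discusses the limits of the result.

## II. Part I: Black holes that settle down

**Surfaces**

Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension $d\ge4$. Cauchy surfaces are taken to be smooth and spacelike, hence acausal. We use standard causality theory [1, 17] and the following theorem of Bernal and Sánchez [18]: *a compact, acausal, spacelike submanifold with boundary, connected or not, is contained in a Cauchy surface.*

By a *surface* we mean a smooth, closed, embedded, acausal, spacelike submanifold $S$ of codimension two, with a future-directed null normal $\ell$. Its *generators* are the geodesics $\gamma_y(s)=\exp(s\ell(y))$, $y\in S$. The null second fundamental form $\chi(X,Y)=-g(\ell,\nabla_XY)$ and the expansion $\theta=\operatorname{tr}\chi$ evolve along them by
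$$
\chi'=-\chi^2-R,\qquad \theta'=-W,\qquad W:=|\chi|^2+\mathrm{Ric}(\gamma',\gamma'), \tag{2.1}
$$
where $R$ is the tidal curvature in a parallel frame. The values of $\chi$, $\theta$ and $W$ at a point are the same for every cross-section of the generators through that point. The null energy condition (NEC) gives $W\ge0$. We call $S$ *outer trapped* if $\theta<0$, and a *MOTS* if $\theta=0$.

To give the word "outer" a meaning, call $S$ *enclosing* if, in a Cauchy surface containing it, $S$ bounds a compact domain and $\ell$ is the outgoing normal. Projection along a timelike vector field identifies all Cauchy surfaces, embeds every surface, and keeps $\ell$ transverse to it. Hence the property does not depend on the Cauchy surface. By isotopy extension, it is preserved under smooth deformation through surfaces.

Let $\mathcal T$ be the union of all enclosing outer trapped surfaces, and $\mathcal M$ the union of all enclosing MOTS.

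**Hypotheses**

Let the exterior $\mathcal D$ be the chronological past of a family of future-inextendible timelike curves. The standard example is $I^-(\mathscr I^+)$. The black hole is $B=M\setminus\mathcal D$, its interior is $B^\circ$, and the event horizon is $H=\partial B$. Then $I^+(B)\subset B^\circ$, and from each point of $H$ issues a future-inextendible null geodesic in $H$.

We say that the black hole *settles down in $C^m$* if there is a properly embedded collar
$$
N=[0,\infty)\times[-\delta,\delta]\times F\subset M
$$
with the three properties below. Here $F$ is a closed $(d-2)$-manifold, possibly disconnected. The coordinates are $(t,x,y)$, with $t$ increasing to the future.

**(H1)** The slices $A_\tau=\{t=\tau\}$ are acausal in $M$. The metric $g$ and its derivatives up to order $m$ approach those of a smooth $t$-independent Lorentzian metric $\hat g$, uniformly as $t\to\infty$. For $\hat g$ the slices are spacelike, $\partial_t$ is timelike where $x>0$, and $dx$ is timelike where $x<0$. At $x=0$,
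$$
\hat g(\partial_t,\cdot)=b\,dx\ \text{ with } b>0,\qquad \partial_x\hat g_{tt}<0,\qquad \partial_x\hat\theta>0. \tag{2.2}
$$
Here $\hat\theta$ is the expansion of the surfaces of constant $t$ and $x$, on the side of increasing $x$.

**(H2)** The outer wall $\Gamma=\{x=\delta\}$ lies in $\mathcal D$, and the inner wall $\{x=-\delta\}$ lies in $B$.

**(H3)** To the future of some Cauchy surface, $H$ is contained in $N$. The set $B$ meets each Cauchy surface in a compact set.

Condition (2.2) says that $x=0$ is a Killing horizon of $\hat g$, so $\hat\theta=0$ there, with positive surface gravity and with outer trapped surfaces just inside. Condition (H3) says that the collar accounts for all the final black holes and that they hide no further asymptotic end.

Every subextremal Kerr metric can serve as $\hat g$. In ingoing coordinates, write $\Delta=r^2-2mr+a^2$ and $\varrho^2=r^2+a^2\cos^2\vartheta$. Take $t=v-r$, $x=r-r_+$, a co-rotating azimuth and small $\delta$. Only the last inequality in (2.2) needs comment. The spheres have area element $\sqrt{\mathcal A}\sin\vartheta$, where $\mathcal A=(r^2+a^2)^2-a^2\Delta\sin^2\vartheta$ increases with $r$. The outgoing null normal of the form $dr-\alpha\,dv$ has $\ell(r)=\Delta/2\varrho^2+O(\Delta^2)$. Thus $\hat\theta=\ell(r)\,\partial_r\log\sqrt{\mathcal A}$ has a simple zero at $r_+$, with positive slope.

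**The result**

**Theorem.**

*(a) If the black hole settles down in $C^1$, every point of $B^\circ$ lies on an enclosing outer trapped surface.*

*(b) If it settles down in $C^3$ and the NEC holds, then $H\subset\overline{\mathcal M}$. Moreover, each sufficiently late slice $A_\tau$ contains an enclosing MOTS $S_\tau$, and $B\cap J^-(S_\tau)\subset\overline{\mathcal M}$.*

*All the surfaces can be taken diffeomorphic to $F$.*

The last inclusion says that MOTS are dense in the part of the black hole lying to the past of the late quasi-local horizon.

The bound in the opposite direction is classical, and is the premise of Eardley's conjecture:

**(V)** No enclosing surface with $\theta\le0$ meets $\mathcal D$.

This is the invisibility theorem for strongly asymptotically predictable spacetimes obeying the NEC ([1], §9.2; [2], §12.2). We use it only as a hypothesis of the following statement.

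**Corollary (Eardley's conjecture).** *Under the hypotheses of (b) and (V),*
$$
\mathcal T=B^\circ,\qquad \partial\mathcal T=H,\qquad H\subset\overline{\mathcal M}\subset B .
$$

Indeed, $\mathcal T$ is open because outer trapped surfaces survive small deformations. So (V) gives $\mathcal T\subset B^\circ$ and $\mathcal M\subset B$, and the Theorem gives the rest.

## III. Part II: The red shift and outer trapped surfaces

After shifting $t$, we may assume that all slices are spacelike and that $\partial_t$ is timelike on $\Gamma$. Put $A^\epsilon_\tau=A_\tau\cap\{x\ge-\epsilon\}$. For each small $\epsilon>0$ there is a time $T(\epsilon)$ after which the following hold.

(i) In $\{x\le-\epsilon\}$, the function $x$ decreases along future causal curves at a definite rate. This region lies in $B^\circ$.

(ii) In $\{x\ge\epsilon\}$, the field $\partial_t$ is timelike. This region lies in $I^-(\Gamma)\subset\mathcal D$.

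(iii) If $\tau\ge T(\epsilon)$, then $\{t>\tau,\ x\ge-\epsilon\}\subset I^+(A_\tau^\epsilon)$.

For (i), $dx$ is uniformly timelike, so every future-inextendible timelike curve from the region reaches the inner wall. The region therefore lies in $B$. Applying this with $\epsilon/2$ and increasing $T$ places it in $B^\circ$. For (ii), follow $\partial_t+c\,\partial_x$ with small $c>0$. For (iii), note that by (2.2) the future normal of the slices decreases $x$ near $x=0$. Follow this normal to the past until $x\ge\epsilon$, then follow $-\partial_t$, stopping when $t=\tau$.

In particular, $x\to0$ on $H$ as $t\to\infty$.

The first lemma says that a signal from strictly inside the black hole cannot linger near the horizon. It is related to the uniqueness results of [14, 15], but needs only $C^1$ convergence.

**Lemma 1.** *Suppose $J^+(p)$ contains points $z_k\in N$ with $t(z_k)\to\infty$ and $\liminf x(z_k)\ge0$. Then $I^-(p)\subset I^-(\Gamma)$. In particular, $p\notin B^\circ$.*

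*Proof.* Choose $\alpha>0$ with $\partial_x\hat g_{tt}+2\alpha b<0$ on $x=0$. Let $\eta$ be small; the constants below do not depend on it. Choose $T\ge T(\eta)$ so that $\{t\ge T\}$ excludes $p$ and $|g-\hat g|_{C^1}\le\eta$ there. By (ii), we may assume that $J^+(p)$ misses $\{t\ge T,\ x\ge\eta\}$.

Join $p$ to $z_k$ by a causal geodesic. For large $k$ we have $x(z_k)>-\eta$. By (i), the geodesic traced back from $z_k$ stays in $\{|x|<\eta\}$ until it reaches $A_T$.

Parametrize this portion by $t$, with velocity $V=\partial_t+w$, where $w$ is tangent to the slices. Causality bounds $w$, and the geodesic equation then bounds $\dot w$. By (2.2),
$$
0\ge g(V,V)\ge 2b\dot x+c|w|^2-C\eta .
$$
Divide by $b$ and integrate over any unit interval. Since $|x|<\eta$, we get $\int|w|^2\le C\eta$. The bound on $\dot w$ now gives $|w|\le C\eta^{1/3}$.

Let $p'\in I^-(p)$. The compact set $J^+(p)\cap A_T\cap\{|x|\le\eta\}$ lies in the open set $I^+(p')$. So does its translate in $x$ by some $h_0\in(0,\eta)$, independent of $k$.

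Displace the geodesic in $x$ by $\sigma h(t)$, where $h=h_0e^{\alpha(t-T)}$ and $0\le\sigma\le1$. As long as $h\le2\eta$, the new velocity $V_\sigma$ satisfies
$$
\frac{\partial}{\partial\sigma}\,g(V_\sigma,V_\sigma)=h\left(\partial_x\hat g_{tt}|_{x=0}+2\alpha b+O(\eta^{1/3})\right)<0 .
$$
The curve with $\sigma=1$ is therefore timelike, and it starts in $I^+(p')$. For large $k$ it lasts until $h=2\eta$, when it has $x\ge\eta$. By (ii), $p'\in I^-(\Gamma)$. ∎

**Lemma 2.** *Let $p\in B^\circ$. For all small $\epsilon$, and then all large $\tau$, there is a Cauchy surface $\Sigma$ containing $p$ and $A_\tau^\epsilon$ with the following property. Every smooth graph $\{x=u(y)\}\subset A_\tau$ with $|u|<\epsilon$ bounds a compact domain $\Omega\subset\Sigma$ on the side $x<u$, and $p$ is in the interior of $\Omega$.*

*Proof.* By Lemma 1, $J^+(p)$ misses $A^\epsilon_\tau$ for small $\epsilon$ and large $\tau$. By (iii), $J^-(p)\cap A_\tau^\epsilon$ lies in the fixed compact set $J^-(p)\cap J^+(A_{T(\epsilon)})$. Since the collar is properly embedded, this intersection is also empty for large $\tau$. Hence $A^\epsilon_\tau$, together with a small spacelike disc through $p$, is acausal. Extend this union to a Cauchy surface $\Sigma$.

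We claim that $\Sigma\cap H\subset A_\tau^\epsilon$. Let $q\in\Sigma\cap H$ and follow a horizon generator from $q$. By (H3) it eventually lies in $\{t>\tau\}$, and by (i) and (ii) it cannot enter this set through the walls. If it does not meet $A_\tau$, then $q$ itself has $t>\tau$ and $|x|<\epsilon$. By (iii), this contradicts the acausality of $\Sigma$. So the generator meets $A_\tau$, necessarily in $A^\epsilon_\tau$, and acausality forces the meeting point to be $q$.

It follows that $(\Sigma\cap B)\setminus A_\tau^\epsilon$ is open and closed in $\Sigma\setminus A^\epsilon_\tau$. The inner edge of $A^\epsilon_\tau$ lies in $B^\circ$ and the outer edge lies in $\mathcal D$. Therefore
$$
\Omega=\big((\Sigma\cap B)\setminus A^\epsilon_\tau\big)\cup\big(A^\epsilon_\tau\cap\{x\le u\}\big)
$$
is closed, has the graph as its whole boundary, and contains $p$ in its interior. It is compact by (H3). ∎

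By deformation, every smooth graph in every slice is enclosing.

To make a surface pass through $p$, we push a thin finger into $\Omega$. This is a general form of Ben-Dov's inverted tube [8], obtained by the bending technique familiar from scalar and mean curvature surgery [19].

**Lemma 3.** *Let $\Omega$ be a compact domain with outer trapped boundary in a Cauchy surface. Every interior point $p$ of $\Omega$ lies on an enclosing outer trapped surface diffeomorphic to $\partial\Omega$.*

*Proof.* Join $\partial\Omega$ to $p$ by an embedded arc in $\Omega$ that leaves $\partial\Omega$ orthogonally and does not return to it. Choose coordinates $(\xi,\zeta)\in\mathbb R^{d-2}\times\mathbb R$ near the arc, so that the arc lies on the axis $\xi=0$, the domain is $\{\zeta\ge0\}$, and the metric is Euclidean on the axis. Put $\rho=|\xi|$.

A hypersurface with Euclidean outward normal $\nu$ and Euclidean second fundamental form $\mathrm{II}$ has expansion
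$$
\theta=\operatorname{tr}\mathrm{II}+O(\rho|\mathrm{II}|)+\beta(\xi,\zeta,\nu), \tag{3.1}
$$
where $\beta$ is a fixed smooth function. On $\partial\Omega$ we have $\mathrm{II}=0$ and $\theta<0$. Hence $\beta\le-c+C(\rho+\zeta+|\nu+\partial_\zeta|)$ for some $c>0$.

Fix a small $\rho_0$ and let $r\ll\rho_0$. Remove from $\Omega$ a solid of revolution whose boundary has three pieces. The first is the funnel
$$
\zeta=2\sqrt{r(\rho_0-r)}-2\sqrt{r(\rho-r)},\qquad r\le\rho\le\rho_0 .
$$
The second is the cylinder $\rho=r$. The third is a hemisphere of radius $r$ with its tip at $p$.

The slope angle $\omega$ of the funnel satisfies $\sin\omega=\sqrt{r/\rho}$. Its principal curvatures are $-\sin\omega/\rho$, with multiplicity $d-3$, and $\sin\omega/(2\rho)$. By (3.1),
$$
\theta\le-c+C\left(\rho_0+\sqrt{r\rho_0}\right)+\left(C-\frac1{2\rho}\right)\sin\omega<0
$$
when $\rho_0$ is small. On the cylinder and the hemisphere, $\theta\le-1/r+C<0$.

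On $\rho_0/2\le\rho\le\rho_0$ the funnel is $O(\sqrt r)$ in $C^2$. A cutoff therefore joins it to $\zeta=0$ while keeping $\theta<0$. At the two remaining junctions the profile $\rho(\zeta)$ is $C^1$ and piecewise smooth. Mollify it locally. Its first derivative changes arbitrarily little, and its second derivative stays arbitrarily close to the interval between the one-sided values. Since $\theta$ is affine in the second derivative, it remains negative. ∎

*Proof of Theorem (a).* Apply Lemma 2 with $u=-\epsilon/2$. By (2.2) and $C^1$ convergence, this surface is outer trapped for small $\epsilon$ and large $\tau$. Now apply Lemma 3. ∎

## IV. Part III: Tendrils with zero expansion

The finger of Lemma 3 has large negative expansion. To keep $\theta=0$ we must leave the Cauchy surface and move along light rays.

**Free points**

Call $\gamma_y(a)$, with $a\le0$, a *free point* of $S$ if $\gamma_y(a')\notin I^-(S)$ for some $a'<a$. These are the points strictly before the cut point of the past-directed generator. We recall their standard properties [17].

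**(F1)** Points of $\gamma_y$ just to the past of $S$ are free. Suppose $q=\gamma_y(a)$ is free and $a<0$. Then the later points up to $S$ are free, and $\gamma_y$ is the only causal curve from $q$ to $S$. The segment contains no focal point of $S$ and no conjugate pair. Write $C_a(s)$ for the null second fundamental form of the future light cone of $q$ along $\gamma_y$. Then
$$
\chi(s)<C_a(s),\qquad a<s\le0 .
$$
Indeed, $S$ avoids the interior of the cone of a slightly earlier point $\gamma_y(a')$, so $\chi\le C_{a'}<C_a$.

**(F2)** A smooth cross-section $S'=\{\gamma_y(-f(y))\}$ consisting of free points is a surface. To check acausality and injectivity, take a causal curve from the point over $y$ to the point over $y'$ and continue it along $\gamma_{y'}$. Then (F1) gives $y=y'$. Scaling $f$ shows that $S'$ is enclosing if $S$ is. Since $I^-(S')\subset I^-(S)$, free points of $S$ on the past generators of $S'$ are free for $S'$.

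**(F3)** Strictly ordered solutions of the Riccati equation in (2.1) remain so. Toward the past, a solution can diverge only to $+\infty$. Hence a solution below $C_a$ at $s_0$ extends to $(a,s_0]$.

We need freedom to survive perturbations that are *not* small in $C^2$.

**Lemma 4.** *Let $q=\gamma_y(a)$, $a<0$, be free for $S$. Let $\iota_k$ be smooth embeddings, bounded in $C^2$ and converging in $C^1$ to the inclusion of $S$, with null normals converging to $\ell$. Denote their images by $S^k$ and their null second fundamental forms by $\chi^k$. Suppose that along any sequence of points tending to $y$, all limit points of $\chi^k$ are less than $C_a(0)$.*

*Then $S^k$ is a surface for large $k$. If $y_k\to y$, the point at parameter $a$ on its generator from $y_k$ is free for large $k$.*

By (F1), the hypothesis on $\chi^k$ is automatic if the convergence is $C^2$ near $y$.

*Proof.* Suppose that infinitely many $S^k$ contain two distinct causally related points. The causal relation is closed and $S$ is acausal, so along a subsequence both converge to the same point of $S$. By strong causality, their chords have a causal limiting direction. By $C^1$ convergence, this direction is tangent to $S$, which is impossible. So $S^k$ is a surface.

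The hypotheses persist if $a$ is slightly decreased, because the limit points of $\chi^k$ form a compact set. It therefore suffices to show that the point $q_k$ at parameter $a$ is not in $I^-(S^k)$. Suppose instead that $\iota_k(y_k')\in I^+(q_k)$. Since $q_k\to q$, (F1) gives $y'_k\to y$.

For $(q',z)$ near $(q,y)$, let $v=\exp_{q'}^{-1}z$ on the smooth branch determined by $\gamma_y$, and put $\Phi(q',z)=-\frac12g(v,v)$. If $z\in I^+(q')$, a timelike geodesic joins the two points. By uniqueness of the causal curve from $q$ to $y$, this geodesic lies on our branch. Thus $\Phi(q',z)>0$.

In a chart of $S$, the function $\Phi_k=\Phi(q_k,\iota_k(\cdot))$ vanishes with its gradient at $y_k$, and it is positive at $y_k'$. At $(q,y)$, the gradient of $\Phi$ in its second argument is $-|a|\ell$, and its Hessian on $T_yS$ is $-|a|C_a(0)$. Using the $C^2$ bound, we find on the segment from $y_k$ to $y_k'$ that
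$$
D^2\Phi_k=|a|\left(\chi^k-C_a(0)\right)+o(1).
$$
This is negative definite for large $k$, contradicting Taylor's theorem. ∎

**Sliding along a generator**

Eardley observed that a MOTS on which $W$ does not vanish identically admits small deformations moving a given point in any direction ([6], Proposition 4). The next result gives a deformation of finite length. Its logarithmic cutoff is the device behind Gromov's local flexibility lemma, proved in general by Bär and Hanke [20].

**Proposition 5.** *Assume the NEC. Let $S$ be an enclosing MOTS with $W>0$ at $z\in S$. Then every free point $q=\gamma_z(-L)$ lies on an enclosing MOTS diffeomorphic to $S$.*

*Proof.* Assume $L>0$, write $\gamma=\gamma_z$, and fix $a<-L$ with $\gamma(a)$ free.

*Step 1: a path of wave fronts.* For $\lambda\in[-L,0]$, let $c(\lambda)$ be the trace-free part of $\chi(\lambda)$. The NEC gives $\theta(\lambda)\ge0$, so
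$$
c(\lambda)\le\chi(\lambda)<C_a(\lambda).
$$
Since $d\ge4$, the space of trace-free symmetric forms has dimension at least two. We can therefore choose an arbitrarily small such form $e$ off the curve $\{-c(\lambda)/\lambda:\ -L\le\lambda<0\}$. Then $c(\lambda)+\lambda e$ is trace-free, less than $C_a(\lambda)$, and nonzero for $\lambda<0$.

Let $\chi_\lambda(s)$ solve the Riccati equation along $\gamma$ with
$$
\chi_\lambda(\lambda)=c(\lambda)+\lambda e .
$$
Then $\chi_0=\chi$. By (F3) and compactness, $\chi_\lambda$ exists on $(a,\lambda+h]$ for some $h>0$ independent of $\lambda$, and it stays below $C_a$.

The trace of $\chi_\lambda$ is non-increasing and vanishes at $s=\lambda$. At that point $W>0$: for $\lambda<0$ because the shear is nonzero, and for $\lambda=0$ by hypothesis. So $s=\lambda$ is the only zero of the trace, and it is simple.

Choose $0=\lambda_0>\lambda_1>\dots>\lambda_J=-L$ with gaps less than $h/2$. We shall construct enclosing MOTS $S_j$ with three properties:

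- $S_j$ passes through $\gamma(\lambda_j)$, with null normal $\gamma'$;
- its null second fundamental form there is $\chi_{\lambda_j}(\lambda_j)$;
- $\gamma(a)$ is free for $S_j$.

We start with $S_0=S$, and $S_J$ will be the required surface. Given $S_j$, parametrize its generators so that $S_j=\{s=\lambda_j\}$.

*Step 2: moving slightly forward.* Let $S^+$ be the cross-section $s=s_+:=\lambda_j+\eta$, where $0<\eta<h/2$. It converges smoothly to $S_j$ as $\eta\to0$. By (F1), Lemma 4 and compactness, we can fix $\eta$ so that $S^+$ is an enclosing surface for which $\gamma(a)$ and all points of $S_j$ are free.

*Step 3: changing the curvature in a small disc.* Take coordinates $y$ on $S^+$, centered and orthonormal at $\gamma(s_+)$. In a spacetime chart there, take a constant vector $n$ with $g(n,\gamma')=1$ at $\gamma(s_+)$. For $\mu\in[0,1]$, put
$$
\lambda(\mu)=\lambda_j+\mu(\lambda_{j+1}-\lambda_j),\qquad P(\mu)=\chi_{\lambda_j}(s_+)-\chi_{\lambda(\mu)}(s_+).
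$$
These forms are defined because $s_+<\lambda_{j+1}+h$.

Let $\kappa:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$
\mu_k(y)=\kappa\!\left(\frac{-\log|y|}{k}\right),\qquad \phi_k(y)=\tfrac12P(\mu_k(y))(y,y). \tag{4.1}
$$
The function $\phi_k$ is smooth. It vanishes for $|y|\ge e^{-k}$ and is exactly quadratic for $|y|\le e^{-2k}$. Since $|y||D\mu_k|+|y|^2|D^2\mu_k|\le C/k$,
$$
\|\phi_k\|_{C^1}\to0,\qquad D^2\phi_k=P(\mu_k)+O(1/k).
$$

Displace $S^+$ by $\phi_kn$ to obtain $S^k$. This displacement and its multiples by numbers in $[0,1]$ are $C^1$ small. The first part of the proof of Lemma 4 shows that they all give surfaces, so $S^k$ is enclosing for large $k$. On the disc $D_k=\{|y|\le2e^{-k}\}$ we have, uniformly,
$$
\chi^k(y)=\chi_{\lambda_j}(s_+)-D^2\phi_k(y)+o(1)=\chi_{\lambda(\mu_k(y))}(s_+)+o(1). \tag{4.2}
$$
At $y=0$ the generator is still $\gamma$, and $\chi^k(0)=\chi_{\lambda_{j+1}}(s_+)$ exactly.

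*Step 4: restoring $\theta=0$.* Give the points of $S^k$ the parameter value $s_+$, and fix $a'\in(a,-L)$. The generators of $S^k$ from $D_k$ converge uniformly to $\gamma$. By (4.2) and continuous dependence in (2.1), their expansions satisfy
$$
\theta^k(y,\cdot)-\operatorname{tr}\chi_{\lambda(\mu_k(y))}\longrightarrow0\quad\text{in }C^1[a',s_+],
$$
uniformly for $y\in D_k$. By Step 1, for large $k$ each $\theta^k(y,\cdot)$ has exactly one zero $s_k(y)$ in $(a',s_+)$, and this zero is simple. The implicit function theorem shows that $s_k$ is smooth.

Where $e^{-k}<|y|\le2e^{-k}$, the generators and their expansions are those of $S_j$. Uniqueness of the zero gives $s_k=\lambda_j$ there. Extend $s_k$ by this constant outside $D_k$, and let $S_{j+1}$ be the cross-section $s=s_k(y)$ of the generators of $S^k$. Its expansion vanishes identically. Since $s_k(0)=\lambda_{j+1}$, it has the first two required properties.

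*Step 5: acausality.* We claim that for large $k$, every point of $S_{j+1}$ is free for $S^k$. Otherwise there are exceptions over points $y_k$ converging to some $y_\infty$.

If $y_\infty\ne0$, then $S^k=S^+$ near $y_\infty$, and the points in question lie on $S_j$. Step 2 and Lemma 4 show that they are free.

If $y_\infty=0$, then by (4.2) all limit points of $\chi^k$ belong to the compact family $\{\chi_{\lambda(\mu)}(s_+)\}$, which lies below $C_a(s_+)$. Lemma 4 shows that the generators from $y_k$ are free back to $s=a$, and $s_k>a$.

This proves the claim, and the second case also shows that $\gamma(a)$ is free for $S^k$. Fix such a large $k$. By (F2), $S_{j+1}$ is an enclosing surface for which $\gamma(a)$ is free. The induction is complete. ∎

The disc may become very small from one step to the next. This causes no difficulty, because the step length was fixed in Step 1 using only the geometry along $\gamma$.

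## V. Part IV: Reaching the event horizon

**Creating shear**

The hypothesis $W>0$ cannot simply be assumed. It fails, for instance, on the late horizon of a black hole that becomes exactly stationary. We now replace it by a condition that the late-time MOTS will always satisfy.

Call a MOTS *nondegenerate* if, for some vector field $X$ along it with $g(X,\ell)>0$, the linearized expansion
$$
\mathcal L\psi=\delta_{\psi X}\theta
$$
is an isomorphism from $C^{2,1/2}$ to $C^{0,1/2}$. This is the elliptic stability operator of [5].

**Proposition 6.** *Assume the NEC. If $S$ is a nondegenerate enclosing MOTS, every open neighborhood $O$ of a free point $q=\gamma_z(-L)$ meets an enclosing MOTS diffeomorphic to $S$.*

*Proof.* Assume $L>0$. By Lemma 4 there is a closed disc $D\subset S$ around $z$ such that $\gamma_y(-L)$ is free and lies in $O$ for all $y\in D$. Choose a smooth $f$ supported in $D$, with $0\le f\le L$ and $f(z)=L$. For $\mu\in[0,1]$, let $S(\mu)$ be the cross-section $s=-\mu f$.

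Let $m(\mu)$ be the maximum of $W$ over $D$ on all the $S(\mu')$ with $\mu'\le\mu$. This function is continuous and non-decreasing. By (2.1),
$$
|\theta|\le L\,m(\mu)\quad\text{on }S(\mu). \tag{5.1}
$$
If $m(0)>0$, Proposition 5 applies at a point of $D$. If $m(1)=0$, then $S(1)$ is a MOTS through $q$. In the remaining case $m$ has a last zero $\mu_*<1$, and $S_*=S(\mu_*)$ is a MOTS.

We first show that $S_*$ is nondegenerate. Vary $S$ with velocity $\psi X$, and let $Y$ be the resulting Jacobi field along the generators. The generators remain null, so $g(Y,\gamma')$ is constant along each of them. Between $S$ and $S_*$ over $D$, the non-negative quantity $W$ is zero, so its first variation vanishes. By (2.1), $\delta\theta$ is constant there along each generator. Thus $\delta_Y\theta=\mathcal L\psi$ on $S_*$.

Let $X_*$ be the parallel transport of $X$ to $S_*$. The field $Y-\psi X_*$ is orthogonal to $\gamma'$ and supported over $D$. It is therefore tangent to the null hypersurface. The differential of $\theta$ along that hypersurface vanishes on $S_*$ over $D$, since $\theta=0$ on $S_*$ and $W=0$ there. Hence $\delta_{\psi X_*}\theta=\mathcal L\psi$, and $S_*$ is nondegenerate.

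Next choose $\mu_k\downarrow\mu_*$ and $y_k\in D$ such that the value of $W$ on $S(\mu_k)$ over $y_k$ is $m_k:=m(\mu_k)>0$. Then $m_k\to0$, and we may assume $y_k\to y_*\in D$. The expansions of the $S(\mu_k)$ are bounded in $C^2$. By (5.1) and interpolation,
$$
\|\theta\|_{C^{0,1/2}}\le C\|\theta\|_{C^0}^{3/4}\|\theta\|_{C^2}^{1/4}\le Cm_k^{3/4}.
$$
The implicit function theorem at $S_*$ gives a MOTS $\tilde S_k$ within $Cm_k^{3/4}$ of $S(\mu_k)$ in $C^{2,1/2}$. It is smooth by elliptic regularity. It is an enclosing surface because it is $C^2$ close to $S_*$.

Normalize $\ell$ against a fixed timelike field, which changes $W$ only by a bounded positive factor. Then $W$ is a smooth function of the 2-jet of the surface, and it is non-negative by the NEC. Every such function satisfies $|dW|\le C\sqrt W$ locally, so $\sqrt W$ is locally Lipschitz. On $\tilde S_k$ over $y_k$ we therefore have
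$$
\sqrt W\ge c\,m_k^{1/2}-Cm_k^{3/4}>0
$$
for large $k$.

Finally, $\gamma_{y_*}(-L)\in O$ is a free point of $S_*$, strictly to its past. By Lemma 4, the generator of $\tilde S_k$ over $y_k$ has a free point in $O$. Proposition 5 gives a MOTS through that point. ∎

**The late marginal surfaces**

The next lemma is a perturbation argument of the kind used in [5]; compare also [16].

**Lemma 7.** *If the black hole settles down in $C^3$, each late slice contains a nondegenerate enclosing MOTS $S_\tau=\{x=u_\tau(y)\}$. The function $u_\tau$ depends continuously on $\tau$ and tends to zero.*

*Proof.* For $\hat g$, the graph $u=0$ is a MOTS. Its elliptic operator $\hat{\mathcal L}$ in the direction $\partial_x$ has zeroth-order coefficient $\hat{\mathcal L}1=\partial_x\hat\theta>0$. It is injective by the maximum principle, and has index zero, so it is invertible.

Regard the expansion of a graph in $A_\tau$ as a map from $C^{2,1/2}$ to $C^{0,1/2}$. By $C^3$ convergence of the metric, this map and its derivative converge to those for $\hat g$, uniformly near $u=0$. The implicit function theorem gives $u_\tau$ and the invertibility of the linearization there. Elliptic regularity gives smoothness, and graphs are enclosing by Lemma 2. ∎

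*Proof of Theorem (b).* Let $E_\tau=A_\tau\cap\{x\ge u_\tau\}$. We begin with an observation:
$$
J^-(S_\tau)\setminus I^-(E_\tau)\subset\overline{\mathcal M}. \tag{5.2}
$$
A point of the left side either lies on $S_\tau$ or is joined to it by a normal null geodesic. This geodesic cannot be the ingoing one, which passes through $I^-(E_\tau)$ just before reaching $S_\tau$. So the point lies on a generator. It is not in $I^-(S_\tau)$, so all later points of the generator up to $S_\tau$ are free. Proposition 6 now gives (5.2).

Let $q\in H$, and let $O$ be a neighborhood of $q$. Take a timelike segment in $O$ through $q$, from a point $q_-$ in its past to a point $p\in B^\circ$ in its future. Along the horizon generator from $q$ we have $t\to\infty$ and $x\to0$. Lemma 1 gives $q_-\in I^-(\Gamma)$, and hence $q_-\in I^-(E_\tau)$ for large $\tau$.

Apply Lemma 2 to $p$ and $u=u_\tau$. Let $E\supset E_\tau$ be the closure of $\Sigma\setminus\Omega$. Then $q_-\in I^-(E)$, whereas $p\notin J^-(E)$ because $\Sigma$ is acausal. Since $J^+(q_-)\cap E$ is compact, the segment contains a point
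$$
o\in J^-(E)\setminus I^-(E),
$$
and this point is strictly to the past of $\Sigma$. A causal curve from $o$ to an interior point of $E$ could be deformed into a timelike curve to $E$. So $o\in J^-(S_\tau)$, and (5.2) gives $o\in\overline{\mathcal M}$. As $O$ was arbitrary, $q\in\overline{\mathcal M}$.

It remains to consider $p\in B^\circ\cap J^-(S_{\tau_1})$. The set of $\tau\ge\tau_1$ with $p\in J^-(E_\tau)$ is nonempty and closed, and it is bounded by Lemma 1. Let $\tau$ be its largest element. By continuity of $u_\tau$ we have $p\notin I^-(E_\tau)$.

A causal curve from $p$ to $E_\tau$ cannot end at an interior point, since it could then be continued to a later $E_{\tau'}$. It cannot end on $\Gamma$, since $p\in B$. So it ends on $S_\tau$, and (5.2) applies. ∎

**Limits of the result**

Non-extremality cannot be dropped from (a). Kehle and Unger [21] constructed spherically symmetric collapse to an extremal black hole with no trapped surfaces, so that every symmetric outgoing light cone has $\theta\ge0$. On a compact domain in a Cauchy surface, consider a point where retarded time is least. There the boundary touches one of these cones from inside, so it too has $\theta\ge0$. Thus $\mathcal T$ is empty although $B^\circ$ is not.

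We assume, as Eardley did, that the black hole settles down. Proving this for general collapse is the final state problem. In the Vaidya case, (H1) requires decay of derivatives of the mass function, which Ben-Dov's explicit construction does not need.

Our surfaces have no prescribed sign of the ingoing expansion, and by [8, 9] it cannot in general be required to be negative. We have not shown that the MOTS near $H$ can be chosen stable or outermost, or that every point of $B^\circ$ lies on a MOTS.

**Epilogue**

The set $\mathcal T$ is a candidate for the definition sought in [3] whenever the Cauchy surfaces are non-compact. It refers neither to infinity nor to a slicing, and membership in it is certified by a compact piece of spacetime. Under the hypotheses of the Corollary, it is exactly the interior of the traditional black hole, however violent the intervening dynamics. For the same reason, its boundary inherits the teleology of the event horizon. A canonical quasi-local boundary different from the event horizon must therefore use more than the sign or vanishing of the outgoing expansion.
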